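\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\Cay}{Cay}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
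\newcommand{\eps}{\varepsilon}

\title[Initial ideals of sufficiently ample toric embeddings]{Regular triangulations, Cayley sums, and initial ideals\\ of sufficiently ample toric embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sufficiently ample line bundle on a projective toric variety defines a toric ideal with a squarefree quadratic initial ideal. Equivalently, once a normal fan is fixed, every lattice polytope with long enough edges has a regular unimodular flag triangulation. The Cayley sum of any number of such polytopes has a regular unimodular triangulation, and the bound on the edges does not depend on their number. This extends the theorems of Knudsen--Mumford--Waterman and Liu from a ray in the ample cone to a translate of the whole nef cone. For smooth varieties the triangulations of the Cayley sums can also be chosen flag.
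\end{abstract}

\maketitle

\section*{Introduction}

Let $P$ be a lattice polytope and let $I_P$ be the homogeneous toric ideal of its lattice points. A weight vector determines an initial ideal of $I_P$ and a regular subdivision of $P$. In general the subdivision sees only the radical of the initial ideal \cite{Stu1,Zh}. A triangulation recovers the initial ideal itself when it is unimodular. If it is also flag, the initial ideal is generated by squarefree quadrics. Regular unimodular flag triangulations are called \emph{quadratic}.

Balla, Corey, Makhlin and Schleis \cite{BCMS} extend this picture to any homogeneous ideal $I$. From a regular subdivision they build an ideal $I^w\supseteq\init_wI$, and they study the set $\Omega^*(I)$ of weights for which equality holds. In the toric case, the question of whether this bound is exact on a full-dimensional cone is the existence problem for regular unimodular triangulations, surveyed in \cite{HPPS}. Sturmfels suggested that ideals of smooth projectively normal toric varieties might even have quadratic Gr\"obner bases \cite{Stu2}. Corey and Payne \cite{CP} recently found quadratic triangulations of all smooth reflexive polytopes up to dimension nine.

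For arbitrary polytopes, the basic existence results concern multiples of one polytope. Knudsen, Mumford and Waterman showed that some dilation $cP$ has a regular unimodular triangulation \cite{KKMS}. Liu \cite{Liu}, building on \cite{ALT}, proved that all large dilations have unimodular triangulations, and noted that these can be made regular. High Veronese subrings have quadratic initial ideals \cite{ERT,Sh}, but the ones constructed there are not squarefree. On the other hand, weaker properties such as normality and quadratic generation are known for \emph{all} sufficiently ample line bundles \cite{HSS,Gub}.

The goal of this paper is to obtain quadratic triangulations in the same generality. Let $\Sigma$ be the normal fan of a $d$-dimensional lattice polytope and let $X$ be its toric variety, which may have arbitrary singularities. Edge lengths are always lattice lengths.

\begin{customthm}{A}[cf.\ Theorem~\ref{thm:quadratic}]\label{thm:A}
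There is a number $\ell(\Sigma)$ such that every lattice polytope with normal fan $\Sigma$ and all edges of length at least $\ell(\Sigma)$ has a quadratic triangulation.
\end{customthm}

In other words, there is an ample line bundle $L_0$ on $X$ such that, for every nef line bundle $N$, the ideal of $X$ embedded by $L_0\otimes N$ has a squarefree quadratic initial ideal. Such a statement cannot be obtained one ray at a time. There are infinitely many rays, and if $N$ is not big, the polytopes of $L_0\otimes N^n$ have bounded lattice width.

We deduce Theorem~\ref{thm:A} from a result which triangulates any number of these polytopes compatibly.

\begin{customthm}{B}[cf.\ Theorem~\ref{thm:cayley}]\label{thm:B}
The number $\ell(\Sigma)$ can be chosen so that, for every $r$ and all polytopes $P_1,\dots,P_r$ as in Theorem~\ref{thm:A}, the Cayley sum $\Cay(P_1,\dots,P_r)$ has a regular unimodular triangulation. Thus, if $L_1,\dots,L_r$ are the corresponding line bundles, the ring
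\[\bigoplus_{n_1,\dots,n_r\ge0}H^0(X,L_1^{n_1}\otimes\dots\otimes L_r^{n_r})\]
is generated by the spaces $H^0(X,L_j)$, and its ideal of relations has a squarefree monomial initial ideal.
\end{customthm}

The analogous statement for nef line bundles is false, even after taking powers (Example~\ref{ex:segments}). So one cannot simply triangulate generators of the nef cone and add the results. For smooth fans we obtain more.

\begin{customthm}{C}[cf.\ Theorem~\ref{thm:smooth}]\label{thm:C}
Let $A$ be a smooth $d$-dimensional lattice polytope with a quadratic triangulation. Let $P_1,\dots,P_r$ be lattice polytopes with the normal fan of $A$, whose edges are at least $\binom{d+2}{2}$ times as long as the corresponding edges of $A$. Then $\Cay(P_1,\dots,P_r)$ has a quadratic triangulation.
\end{customthm}

By Theorem~\ref{thm:A}, every smooth projective fan has such a polytope $A$. For toric Fano manifolds of dimension at most nine, the anticanonical polytope will do by \cite{CP}. We do not settle Sturmfels's question, which allows short edges.

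The proof has three steps. In Section~\ref{sec:smooth} we grow a smooth polytope from a fixed small one by moving one facet at a time. Each move adds a Cayley sum of polytopes of lower dimension, which is handled by induction. In Section~\ref{sec:general} we decompose a singular polytope into smooth cells, independently of its nef summand, and fill in the cells from their boundaries. In Section~\ref{sec:quadratic} a sorting rule produces flag triangulations. Section~\ref{sec:consequences} returns to the questions of \cite{BCMS}.

\section{Unimodular families}

\subsection{Weights and Cayley sums}

Fix a lattice $M\cong\bZ^d$ and let $V=M\otimes\bR$. For a polytope $Q\subset V$ and $p\in V^*$, let $Q^p$ be the face on which $p$ is minimal, and let $\lin Q$ be the linear space parallel to $Q$. Faces are nonempty. A rational polytope $Q$ is \emph{smooth} if the primitive edge directions at each vertex form a basis of $M\cap\lin Q$. If the normal fan of $Q$ coarsens that of $C$ and $G=C^p$, we write $Q_G=Q^p$.

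Consider the group of functions on $V^*$ that are given by an element of $M$ on each cone of the normal fan of a lattice polytope $C$. The length of each edge extends to a linear form on this group. A function in the group is the support function of a lattice polytope if and only if all these forms are nonnegative on it. That polytope has the normal fan of $C$ if and only if they are all positive \cite[Section~6.3]{CLS}. In particular:
\begin{enumerate}[label=($*$)]
\item\label{summand} If a lattice polytope $Q$ has the normal fan of $C$ and edges at least $k$ times as long, for an integer $k\ge1$, then $Q=kC+N$ for a lattice polytope $N$ whose normal fan coarsens that of $C$.
\end{enumerate}

A \emph{weight} on a finite set $Q\subset M$ is a function $w\colon Q\to\bR$. We write $Q[w,p]$ for the set of points at which $w+p$ is minimal. These sets are the cells of the regular subdivision given by $w$. When speaking of weights, we identify a lattice polytope with its set of lattice points.

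\begin{definition}
Nonempty finite sets $S_1,\dots,S_r\subset M$ are \emph{independent} if, for some (equivalently, any) choice of $s_j\in S_j$, the $\sum_j(|S_j|-1)$ vectors $s-s_j$ with $s\in S_j\setminus\{s_j\}$ form part of a basis of $M$. A finite family of weighted sets $(Q_j,w_j)$ is \emph{unimodular} if the sets $Q_j[w_j,p]$ are independent for every $p\in V^*$.
\end{definition}

The \emph{Cayley sum} of lattice polytopes $Q_1,\dots,Q_r$ is the convex hull of the polytopes $Q_j\times\{e_j\}$ in $V\times\bR^r$. The weights $w_j$ together form a weight on it, whose cells are the sets $\bigcup_{j\in J}Q_j[w_j,p]\times\{e_j\}$ for nonempty $J$. This is the Cayley trick \cite{HRS}. Hence a family of weighted polytopes is unimodular if and only if it induces a unimodular triangulation of the Cayley sum. We call the family \emph{quadratic} if this triangulation is also flag, i.e.\ any set of pairwise adjacent vertices spans a simplex.

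Both properties pass to subfamilies and to the families of faces $(Q_j^p)$, since these correspond to faces of the Cayley sum. Neither is affected by translating a member or by adding a constant to its weight.

\begin{example}\label{ex:segments}
Let $N_1,N_2\subset\bR^2$ be the segments from $0$ to $(1,1)$ and to $(1,-1)$. Their directions span a sublattice of index two, so no weights make $(c_1N_1,c_2N_2)$ unimodular for any $c_1,c_2\ge1$. Both segments define nef line bundles on the toric surface of $A=N_1+N_2$. Theorem~\ref{thm:B} says that, for one fixed $c$, the pair $(cA+c_1N_1,\,cA+c_2N_2)$ can be made unimodular for all $c_1,c_2\ge0$.
\end{example}

\subsection{Refinements and dilations}

We use two known results. The first is \cite[Lemma~2.3.16]{DRS} applied to the Cayley configuration.

\begin{lemma}\label{lem:refine}
Let $\psi_j$ and $w_j$ be weights on $Q_j$, and let $\eps>0$ be small. Every tuple $(Q_j[\psi_j+\eps w_j,p'])_j$ has the form $(Q_j[\psi_j,q][w_j,p])_j$ for some $q,p\in V^*$. In particular, if the sets $Q_j[\psi_j,q]$ weighted by $w_j$ form a unimodular family for every $q$, then $(Q_j,t\psi_j+w_j)$ is unimodular for $t\gg0$.
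\end{lemma}

\begin{theorem}[{Knudsen--Mumford--Waterman, \cite[Chapter~III]{KKMS}}]\label{thm:KMW}
Let $\cP$ be a finite complex of lattice polytopes, glued along faces by lattice isomorphisms. There are an integer $k\ge1$ and a weight on the lattice points of $k\cP$ which induces a unimodular triangulation of every cell.
\end{theorem}

\begin{example}\label{ex:alcove}
Let $T$ be a unimodular triangulation of $Q$ with ordered vertices. A lattice point of $kQ$ has nonnegative integer barycentric coordinates $y_1,y_2,\dots$ with respect to $T$, with sum $k$. For each $\sigma\in T$, the weight $\sum_{i\le j}(y_i+\dots+y_j)^2$ subdivides $k\sigma$ along the hyperplanes $y_i+\dots+y_j\in\bZ$. This is the alcove triangulation, which is unimodular and flag \cite{KKMS,HPPS}.
\end{example}

Fix $\lambda\in V^*$ that is injective on $M$.

\begin{lemma}\label{lem:dilate}
Let $(Q_j,w_j)_{j=0}^r$ be a unimodular family of polytopes. Let $T$ be the triangulation of $Q_0$ induced by $w_0$, and let $\hat w_0$ be the extension of $w_0$ that is affine on its simplices. Let $\theta$ be a weight on $kQ_0$ inducing a unimodular triangulation of $k\sigma$ for every $\sigma\in T$. Then the family remains unimodular after adjoining $kQ_0$ with the weight
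\begin{equation}\label{eq:dilate}
x\mapsto k\hat w_0(x/k)+\eps\lambda(x)+\eps'\theta(x),\qquad 1\gg\eps\gg\eps'>0.
\end{equation}
If the family is quadratic and the triangulations of the $k\sigma$ are flag, it remains quadratic.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:refine} twice. The first term of \eqref{eq:dilate} gives tuples $(\sigma_0,\dots,\sigma_r,k\sigma_0)$ with $\sigma_0,\dots,\sigma_r$ independent. The second term refines these to
\begin{equation}\label{eq:displaced}
(\sigma_0^p,\dots,\sigma_r^p,k\tau),\qquad\tau=\sigma_0^{p+\lambda}.
\end{equation}
The faces $\sigma_0^p$ and $\tau$ of the unimodular simplex $\sigma_0$ share at most one vertex, because $\lambda$ is constant on their intersection. Hence $\sigma_0^p,\dots,\sigma_r^p,\tau$ are independent. The third term replaces $k\tau$ by unimodular simplices contained in it, and the other entries by faces. This preserves independence.

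For the last claim, let $Z$ be a set of pairwise adjacent points of the enlarged Cayley sum. The \emph{support} of a new point $x\in kQ_0$ is the vertex set of the smallest $\sigma\in T$ with $x\in k\sigma$. The support of an old point is the point itself. Any two points of $Z$ lie in a tuple \eqref{eq:displaced}. This has two consequences. First, since the old triangulation is flag, all supports lie in a single tuple $(\sigma_0,\dots,\sigma_r)$. Second, $\lambda(v)\le\lambda(v')$ whenever $v$ is in the support of a new point of $Z$ and $v'\in Q_0$ is an old point of $Z$. Choose $\mu\in\bR$ weakly between these two sets of values. By independence there is $p$ that is constant on each of $\sigma_1,\dots,\sigma_r$ and equals $\max(\mu-\lambda,0)$ up to a constant on the vertices of $\sigma_0$. For this $p$, the cell \eqref{eq:displaced} contains $Z$. It is triangulated by the join of a simplex with the flag triangulation of $k\tau$, so $Z$ spans a simplex.
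\end{proof}

\section{The smooth setting}\label{sec:smooth}

In this section $C\subset V$ is a smooth lattice polytope of dimension $m$. Its primitive inner facet normals $\rho_i$ are integral linear forms on $M\cap\lin C$.

\subsection{Collars}

Let $Q^\circ\subseteq Q$ be lattice polytopes with the normal fan of $C$. Suppose that $Q^\circ$ is obtained from $Q$ by moving some of the facets inward by one lattice step. The lattice points of $Q\setminus Q^\circ$ are those on the moved facets of $Q$.

\begin{lemma}\label{lem:collar}
Consider a unimodular family of polytopes with the normal fan of $C$, one of which is $Q^\circ$. Let $w$ be a weight on $Q\setminus Q^\circ$. Suppose that, for every moved facet $F$, the $F$-faces of all the members together with $(Q_F,w)$ form a unimodular family. Extend the weight of $Q^\circ$ to $Q$ by $t+w$, where $t\gg0$. Then the family remains unimodular when $Q^\circ$ is replaced by $Q$.

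If only one facet is moved, the same holds with ``quadratic'' in place of ``unimodular''.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:refine} with $\psi=1$ on $Q\setminus Q^\circ$ and $\psi=0$ elsewhere. Let $q\in V^*$ and $G=C^q$. On $\lin C$ we have $q=\sum q_i\rho_i$ with $q_i>0$, summed over the facets containing $G$. Let $s$ be the sum of the $q_i$ that belong to moved facets. The minimum of $q$ on $Q^\circ$ exceeds its minimum on $Q$ by $s$. Hence $Q[\psi,q]$ is
\[Q^\circ_G\ \text{ if }s<1,\qquad Q^\circ_G\cup Q_G\ \text{ if }s=1,\qquad Q_G\ \text{ if }s>1.\]
The other members contribute their $G$-faces. For $s<1$ we get a family of faces of the given family. For $s\ge1$ the face $G$ lies in a moved facet $F$, so the case $s>1$ follows from the hypothesis on $F$.

Let $s=1$ and $p\in V^*$. By the same hypothesis, the cells selected by $p$ in $Q^\circ_G$, in $Q_G$ and in the other $G$-faces are independent. All of them are parallel to $F$. The cell selected in $Q^\circ_G\cup Q_G$ is one of the first two or their union. Taking the union adds one vector, on which the normal of $F$ takes the value $\pm1$. So the vectors still form part of a basis.

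Now suppose that only $F$ is moved. We have shown that the new triangulation is the union of two complexes: the old triangulation, and a copy of the triangulation given by the family of $F$-faces together with $Q_F$. They meet in the triangulation given by the $F$-faces alone, which is an induced subcomplex of each. A union of two flag complexes along a common induced subcomplex is flag.
\end{proof}

\subsection{Sweeping}

For the induction, we have to keep track of polytopes that are defined only over a face of $C$.

\begin{definition}
A \emph{system} on $C$ assigns to every face $G$ of $C$ a unimodular family of polytopes with the normal fan of $G$, indexed by a finite set $J_G$. For $G'\subset G$ we require that $J_G\subseteq J_{G'}$, and that the member indexed by $j\in J_G$ over $G'$ is the $G'$-face of the member indexed by $j$ over $G$, with the restricted weight. The system is \emph{quadratic} if all its families are.

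We say that a polytope $Q$ with the normal fan of $C$ \emph{can be added} to the system if it has a weight for which adjoining $Q_G$ to the family over $G$, for every $G$, gives a system.
\end{definition}

A system on $C$ restricts to a system on each face. Set $k_m=\binom{m+2}{2}$, so that $k_0=1$ and $k_m=k_{m-1}+m+1$.

\begin{proposition}\label{prop:sweep}
Consider a system on $C$ such that $C$ itself is a member of the family over $C$. Let $Q$ be a lattice polytope with the normal fan of $C$ and edges at least $k_m$ times as long. Then $Q$ can be added to the system. If the system is quadratic, it can be kept quadratic.
\end{proposition}

The point is that $k_m$ depends neither on the number nor on the sizes of the other members.

\begin{proof}
We prove both claims by induction on $m$, the case $m=0$ being trivial. By \ref{summand}, after translating we may assume that $C\subset\lin C$ and $Q=k_mC+N$ with $0\in N$. For a vector $v=(v_i)$ let
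\[Q(v)=\{x\in\lin C:\rho_i(x)\ge-v_i\text{ for all }i\}.\]
Write $C=Q(\gamma)$ and $Q=Q(b)$, and let $a=k_m\gamma$. Then $a\le b$.

We first find a path of unit steps from $a$ to $b$ along which the edges stay long. Let $a(t)=a+t(b-a)$. List the pairs $(t,i)$ with $0<t\le1$ for which $a_i(t)$ is an integer greater than $a_i$. Order them by $t$, breaking ties arbitrarily. Starting from $v=a$, increase $v_i$ by one at each pair $(t,i)$. The path ends at $b$, and after the step $(t,i)$ we have
\begin{equation}\label{eq:round}
0\le a_j(t)-v_j\le1\quad\text{for all }j.
\end{equation}

Let $S$ be a minimal set of facets of $C$ with empty intersection. Then $|S|\le m+1$. Write $\sum_{i\in S}\rho_i=\sum c_j\rho_j$, where the $c_j$ are positive integers and the $\rho_j$ on the right span a cone of the normal fan. Set
\[\deg_S v=\sum_{i\in S}v_i-\sum c_jv_j.\]
By Batyrev's criterion \cite[Theorem~6.4.9]{CLS}, the divisor with coefficients $v$ is nef if and only if $\deg_Sv\ge0$ for all such $S$, and ample if and only if all these numbers are positive. Thus $\deg_S\gamma\ge1$ and $\deg_S(b-a)\ge0$. Together with \eqref{eq:round} this gives
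\[\deg_Sv\ \ge\ \deg_Sa(t)-|S|\ \ge\ k_m\deg_S\gamma-(m+1)\ \ge\ k_{m-1}\deg_S\gamma .\]
So every $Q(v)$ on the path is a lattice polytope with the normal fan of $C$ and edges at least $k_{m-1}$ times as long. (This estimate is in the spirit of the Fujita-type bounds in \cite{Mu}.)

The first polytope $Q(a)=k_mC$ can be added by Example~\ref{ex:alcove} and Lemma~\ref{lem:dilate}, applied over all faces at once. Suppose that a polytope $R$ on the path has been added. The next polytope $R'$ is obtained by moving one facet $F$ outward. By induction, $R'_F$ can be added to the restriction to $F$ of the system containing $R$. Let $w$ be its weight, and extend the weight of $R$ to $R'$ by $t+w$ with $t\gg0$. We check that $R_G$ may be replaced by $R'_G$ over each face $G$.
\begin{itemize}
\item If $G\cap F=\varnothing$, then $R'_G=R_G$.
\item If $G\subseteq F$, then $R'_G$ is a face of $R'_F$, and the claim holds by the choice of $w$.
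\item Otherwise $G\cap F$ is a facet of $G$. By smoothness, $R'_G$ is obtained from $R_G$ by moving this facet one lattice step. Lemma~\ref{lem:collar} applies, by the choice of $w$.
\end{itemize}
Thus $R'$ can be added to the original system. Continuing along the path, we reach $Q$.
\end{proof}

\begin{theorem}\label{thm:smooth}
Suppose that $C$ has a quadratic triangulation. If the lattice polytopes $P_1,\dots,P_r$ have the normal fan of $C$ and edges at least $k_m$ times as long, then $\Cay(P_1,\dots,P_r)$ has a quadratic triangulation.
\end{theorem}

\begin{proof}
The faces of $C$ form a quadratic system. Add the $P_j$ one at a time and then omit $C$.
\end{proof}

\section{The general setting}\label{sec:general}

Fix a $d$-dimensional lattice polytope $A$ with normal fan $\Sigma$. Let $\cN$ be the set of lattice polytopes whose normal fans coarsen $\Sigma$. It includes the point $0$. We will subdivide all the polytopes $cA+N$ with $N\in\cN$ according to one pattern.

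\subsection{Marked complexes}

\begin{definition}
A \emph{marked complex} is a finite polyhedral complex $\cC$ of rational polytopes in $V$, together with a face $F(C)$ of $A$ for every cell $C$, such that
\[F(C^p)=F(C)^p\quad\text{for all }p\in V^*.\]
The \emph{depth} of $C$ is $\dim F(C)$.
\end{definition}

The basic example is the complex of faces of $A$ with $F(C)=C$. The definition implies that the normal fan of $C$ refines that of $F(C)$. For $c>0$ and $N\in\cN$ set
\[C(c,N)=cC+N_{F(C)}.\]
This polytope has the normal fan of $C$, and its faces are the polytopes $G(c,N)$ for faces $G$ of $C$. So these polytopes glue to an abstract complex $\cC(c,N)$ with the same face poset as $\cC$. Its cells are lattice polytopes if those of $c\cC$ are. A \emph{weight} on $\cC(c,N)$ is a collection of weights on its cells that agree on faces. Weights on $\cC(c_0,N_0),\dots,\cC(c_r,N_r)$ form a \emph{unimodular family} if $(C(c_j,N_j))_j$ is unimodular for every $C\in\cC$.

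\begin{definition}
A marked complex $\cC'$ is a \emph{regular refinement} of $\cC$ if there is a function $\psi$ on the support of $\cC$, convex and piecewise linear on each cell, with the following properties. The cells of $\cC'$ are the sets $C[\psi,p]$ on which $\psi+p$ attains its minimum over a cell $C\in\cC$, and
\begin{equation}\label{eq:mark}
F(C[\psi,p])=F(C)^p.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:smoothing}
If all cells of $\cC$ have depth at most $\delta$, then $\cC$ has a regular refinement in which all cells of depth $\delta$ are smooth.
\end{lemma}

\begin{proof}
The statement is invariant under dilating $\cC$ while keeping the marks, so we may dilate freely. In particular, we assume that the cells are lattice polytopes.

Let $F$ be a $\delta$-dimensional face of $A$, and let $\pi\colon V\to V/\lin F$ be the projection. Suppose $F(C)=F$. A face $C^p$ is marked by $F$ exactly when $p$ vanishes on $\lin F$, that is, when it is the full preimage in $C$ of a face of $\pi(C)$. All other faces have smaller depth, and they avoid the relative interiors of the fibers of $\pi|_C$. Hence the polytopes $\pi(C)$ with $F(C)=F$ glue to an abstract complex $\cP_F$ of lattice polytopes with respect to $\pi(M)$. Each point of $\cP_F$ has a well-defined fiber in $\cC$. Since $\delta$ is the largest depth, a cell containing a cell marked by $F$ is itself marked by $F$.

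By projective resolution of toric singularities \cite[Section~11.1]{CLS}, there is a smooth $\delta$-dimensional lattice polytope $F'\subset\lin F$ which has a translate of $F$ as a Minkowski summand. Choose $n\ge1$ such that every translate of $nF$ lying in $\lin F$ contains a lattice translate of $F'$ in its relative interior. After dilating $\cC$, every cell marked by $F$ has $nF$ as a Minkowski summand. After dilating again, Theorem~\ref{thm:KMW} gives a weight $h$ on $\cP_F$ inducing unimodular triangulations of the cells. We subtract a constant so that $h<0$. All of this can be arranged for every $F$ simultaneously.

Every fiber contains a translate of $nF$. So for each lattice point $y$ of $\cP_F$ we can choose $s_y\in M$ such that $F'+s_y$ lies in the relative interior of the fiber over $y$. On a cell $C$ marked by $F$, let the graph of $\psi$ be the lower boundary of
\[E_C=\conv\Big(C\times\{0\}\ \cup\bigcup_{y\in\pi(C)\cap\pi(M)}(F'+s_y)\times\{h(y)\}\Big).\]
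On cells of smaller depth let $\psi=0$. By the description of faces above, these definitions agree on common faces.

We check that \eqref{eq:mark} gives well-defined marks. If $F(C)=F$, then each polytope in the union defining $E_C$ has $F\times\{0\}$ as a Minkowski summand, and hence so does $E_C$. A face of a Minkowski sum determines the corresponding faces of the summands. Therefore $C[\psi,p]$ determines $F(C)^p$. For cells of smaller depth this holds by the definition of a marked complex. If $C[\psi,p]$ lies in a face $C^q$, then it equals both $C^q[\psi,p]$ and $C[\psi,p+tq]$ for all $t\ge0$. Since $F(C)^{p+tq}=F(C^q)^p$ for $t\gg0$, the mark does not depend on $C$ either. Finally, $C[\psi,p]^q=C[\psi,p+\eps q]$ and $F(C)^{p+\eps q}=(F(C)^p)^q$ for small $\eps>0$. So we obtain a marked complex.

A new cell of depth $\delta$ has the form $C[\psi,p]$, where $F(C)=F$ has dimension $\delta$ and $p$ vanishes on $\lin F$. The minimum of $p$ on $\pi(C)$ is attained at a lattice point, and $h<0$. So no point of $C\times\{0\}$ lies on the corresponding face of $E_C$, and
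\[C[\psi,p]=\conv\{s_y:y\in\sigma\}+F',\qquad\sigma=\pi(C)[h,p].\]
As $\sigma$ is unimodular, this is lattice isomorphic to the product of a unimodular simplex and $F'$. It is therefore smooth.
\end{proof}

\subsection{Filling in the cells}

Proposition~\ref{prop:sweep} needs a small member to start from. We therefore carry along one member whose triangulation is fixed in advance.

\begin{definition}\label{def:tame}
A marked complex $\cC$ is \emph{tame} if there are positive integers $c_0,c_1$ for which $c_0\cC$ and $c_1\cC$ consist of lattice polytopes, and a triangulation $T$ of $c_0\cC$, with the following property. For every positive multiple $c$ of $c_1$, every $r$ and all $N_1,\dots,N_r\in\cN$, there is a unimodular family of weights $w_0,w_1,\dots,w_r$ on
\[\cC(c_0,0),\ \cC(c,N_1),\ \dots,\ \cC(c,N_r)\]
such that $w_0$ induces $T$.
\end{definition}

\begin{lemma}\label{lem:descend}
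If a regular refinement $\cC'$ of $\cC$ is tame, then $\cC$ is tame.
\end{lemma}

\begin{proof}
For $C\in\cC$ define a convex function on $C(c,N)$ by
\[\psi_{c,N}(z)=\min\{c\,\psi(x):x\in C,\ z-cx\in N_{F(C)}\}.\]
These functions agree on faces. By \eqref{eq:mark}, the set on which $\psi_{c,N}+p$ is minimal is
\[c\,C[\psi,p]+(N_{F(C)})^p=C'(c,N),\qquad C'=C[\psi,p].\]
So $C(c,N)$ is subdivided into the cells $C'(c,N)$ with $C'\subseteq C$, in the same pattern as $C$. In particular, a weight on $\cC'(c,N)$ is also a weight on $\cC(c,N)$. The cell $C'$ selected by $p$ does not depend on $(c,N)$. Hence, given weights as in Definition~\ref{def:tame} for $\cC'$, Lemma~\ref{lem:refine} shows that $t\psi_{c_0,0}+w_0$ and the $t\psi_{c,N_j}+w_j$ form a unimodular family for $\cC$ when $t\gg0$. The first weight still induces $T$.
\end{proof}

\begin{lemma}\label{lem:attach}
Let $C$ be a smooth maximal cell of $\cC$. If $\cC^-=\cC\setminus\{C\}$ is tame, then $\cC$ is tame.
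\end{lemma}

\begin{proof}
Let $(c_0,c_1,T)$ be the data for $\cC^-$ and let $m=\dim C$. We first define data for $\cC$. Extend $T$ to a triangulation $T_1$ of $c_0\cC$ by coning the boundary of $c_0C$ from a rational point $o$ in its relative interior. Theorem~\ref{thm:KMW}, applied after clearing denominators, gives $k$ and a weight $\theta$ on $kT_1$ inducing a unimodular refinement $T'$. Set $c_0'=kc_0$.

Moving all facets of a smooth polytope inward by one lattice step changes the edge lengths by constants that depend only on the normal fan. Choose a common multiple $c_1'$ of $c_0'$ and $c_1$ so large that this operation, applied to $c_1'C$, gives a polytope with the same normal fan and edges at least $k_m$ times as long as those of $c_0'C$. We show that $(c_0',c_1',T')$ works.

Let $c$ be a positive multiple of $c_1'$ and let $N_1,\dots,N_r\in\cN$. Take weights $w_0,\dots,w_r$ for $\cC^-$ as in Definition~\ref{def:tame}. Extend $w_0$ to a function $\hat w_0$ that is affine on the simplices of $T_1$ and has a very negative value at $o$. Then $\hat w_0$ is convex on $c_0C$, with the simplices of $T_1$ as its domains of linearity. Define a weight $w_0'$ on $c_0'\cC$ by \eqref{eq:dilate}. It induces $T'$. By Lemma~\ref{lem:dilate}, the weights $w_0',w_1,\dots,w_r$ form a unimodular family for $\cC^-$.

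We now have a system on $c_0'C$. The family over $c_0'C$ consists of this polytope alone, and the family over a proper face $c_0'G$ consists of $c_0'G,G(c,N_1),\dots,G(c,N_r)$. Let $Q_j=C(c,N_j)$, and let $Q_j^\circ$ be obtained from $Q_j$ by moving all facets inward by one step. It is a lattice polytope since $C$ is smooth. The edges of $Q_j$ are at least as long as those of $c_1'C$. So by Proposition~\ref{prop:sweep} we may add $Q_1^\circ,\dots,Q_r^\circ$ to the system, one at a time. As a result, the family
\begin{equation}\label{eq:inner}
(c_0'C,Q_1^\circ,\dots,Q_r^\circ)
\end{equation}
is unimodular, and so is the following family for every facet $G$ of $C$:
\begin{equation}\label{eq:facet}
\big(c_0'G,\ (Q_1^\circ)_G,\dots,(Q_r^\circ)_G,\ (Q_1)_G,\dots,(Q_r)_G\big).
\end{equation}
For $j=1,\dots,r$ in turn, we use Lemma~\ref{lem:collar} to replace $Q_j^\circ$ by $Q_j$ in \eqref{eq:inner}, taking $w=w_j$ on the boundary of $Q_j$. At each step the families in the hypothesis of that lemma are subfamilies of \eqref{eq:facet}. After subtracting a constant, the new weight on $Q_j$ restricts to $w_j$ on the boundary. Thus we have extended the unimodular family from $\cC^-$ to $\cC$.
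\end{proof}

\begin{proposition}\label{prop:tame}
Every marked complex is tame.
\end{proposition}

\begin{proof}
We use induction on the largest depth $\delta$, starting from the empty complex with $\delta=-1$. By Lemmas~\ref{lem:smoothing} and~\ref{lem:descend}, we may assume that the cells of depth $\delta$ are smooth. The cells of smaller depth form a subcomplex, which is tame by induction. Attach the cells of depth $\delta$ in order of increasing dimension and apply Lemma~\ref{lem:attach}.
\end{proof}

\begin{theorem}\label{thm:cayley}
There is $\ell_0=\ell_0(\Sigma)$ such that any finitely many lattice polytopes with normal fan $\Sigma$ and edges of length at least $\ell_0$ admit weights forming a unimodular family. In particular, their Cayley sum has a regular unimodular triangulation.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:tame} to the complex of faces of $A$. Let $\ell_0$ be the largest edge length of $c_1A$. By \ref{summand}, each of the polytopes has the form $c_1A+N=A(c_1,N)$ with $N\in\cN$.
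\end{proof}

The ring in Theorem~\ref{thm:B} is the semigroup ring of the cone over the Cayley sum. The remaining assertions of that theorem therefore follow from \cite[Corollary~8.9]{Stu1}.

\section{Quadratic initial ideals}\label{sec:quadratic}

As in \cite{BCMS}, the initial form $\init_wf$ collects the terms of $f$ of lowest weight. The subdivision given by $\theta$ thus corresponds to $\init_{-\theta}I_P$. The proof of the next proposition modifies the sorting rule of \cite[Chapter~14]{Stu1}, so that the factors of a standard monomial have nested supports.

\begin{proposition}\label{prop:sorting}
Let $(B_f,w_f)_{f=1}^r$ be a unimodular family of $d$-dimensional lattice polytopes, and let $n_1,\dots,n_r\ge d+1$ be integers. Then $P=\sum_fn_fB_f$ has a quadratic triangulation.
\end{proposition}

\begin{proof}
Let $E$ be the disjoint union of the sets $E_f=B_f\cap M$, and label its elements by distinct positive integers. Call a subset of $E$ a \emph{face} if it spans a simplex in the triangulation of $\Cay(B_1,\dots,B_r)$. A face has at most $d+1$ elements in each $E_f$. The triangulation is regular and unimodular, so we have the following. For $u\in nP\cap M$, among the multisets with sum $u$ that have $nn_f$ elements from each $E_f$, exactly one is supported on a face, and it is the unique one of least total weight.

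For $z\in P\cap M$, denote this multiset by $m(z)$ and its support by $S(z)$. Remove from $m(z)$ one copy of each element of $S(z)$. Let $a_{f,1}(z),\dots,a_{f,n_f}(z)$ consist of $|S(z)\cap E_f|$ zeros, followed by the labels of the remaining elements from $E_f$ in weakly increasing order. Let $\alpha(z)$ be the vector whose coordinates are the $a_{f,i}(z)$ and, for each $v\in E$, the number $-1$ or $0$ according as $v\in S(z)$ or not. This vector determines $z$. Define weights on $P$ as follows: $\theta_0(z)$ is the total weight of $m(z)$, and
\[\theta_1(z)=-|S(z)|,\quad\theta_2(z)=-|S(z)|^2,\quad\theta_3(z)=-\sum_{f,i}i\,a_{f,i}(z),\quad\theta_4(z)=-\Big(\sum_e\alpha_e(z)\Big)^2.\]
Call a multiset $\{z_1,\dots,z_n\}$ of lattice points of $P$ \emph{standard} if:
\begin{enumerate}[label=(\arabic*),start=0]
\item the union of the $S(z_j)$ is a face;
\item an element occurring more than once in some $m(z_j)$ occurs in all of them;
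\item the $S(z_j)$ form a chain under inclusion;
\item $a_{f,i}(z_j)\le a_{f,i'}(z_{j'})$ whenever $i<i'$ and both numbers are nonzero;
\item the $\alpha(z_j)$ form a chain in the coordinatewise order.
\end{enumerate}
Condition (2) implies (0), and conditions (1)--(4) can be checked on pairs. So a multiset is standard if and only if all its pairs are. Every pair $\{z,z\}$ is standard.

We claim that every $u\in nP\cap M$ has exactly one standard decomposition $u=z_1+\dots+z_n$, and that it is the unique decomposition minimizing $\big(\sum_j\theta_i(z_j)\big)_{i=0}^4$ lexicographically.

For existence, take the multiset of $u$ supported on a face, and let $\mu_v$ be the multiplicity of $v$ in it. We split it into $n$ parts. First put one copy of each $v$ into the parts $1,\dots,\min(\mu_v,n)$. Part $j$ receives the set $S_j=\{v:\mu_v\ge j\}$, and $|S_j\cap E_f|\le d+1\le n_f$. For each $f$ there remain the \emph{slots} $(i,j)$ with $|S_j\cap E_f|<i\le n_f$. Order them lexicographically and fill them with the remaining elements from $E_f$ in weakly increasing order, assigning the slot $(i,j)$ to part $j$. These elements have $\mu_v>n$, so the supports do not change. Each part equals $m(z_j)$ for its sum $z_j$, and the element in the slot $(i,j)$ is $a_{f,i}(z_j)$. Conditions (0)--(4) hold, with $\alpha(z_1)\le\dots\le\alpha(z_n)$.

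Next we show that, among the decompositions of $u$ satisfying the conditions before $(i)$, the sum of $\theta_i$ is minimal exactly when $(i)$ holds. In each case the decomposition just constructed shows that the bound is attained.
\begin{itemize}
\item For $i=0$ this is the property recalled at the start of the proof.
\item For $i=1$, each $v$ lies in at most $\min(\mu_v,n)$ of the supports. Equality for all $v$ is equivalent to (1).
\item For $i=2$, let $J_v=\{j:v\in S(z_j)\}$. The sizes of these sets are now fixed, and
\[\sum_j|S(z_j)|^2=\sum_{v,v'}|J_v\cap J_{v'}|\le\sum_{v,v'}\min(|J_v|,|J_{v'}|).\]
Equality holds if and only if the $J_v$ form a chain, which is equivalent to (2).
\item For $i=3$, we may number the parts so that $S(z_j)=S_j$. A decomposition is then a filling of the slots by the remaining elements. By the rearrangement inequality, the sum of $\theta_3$ is minimal exactly when (3) holds.
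\item For $i=4$, each coordinate $\alpha_e$ now takes a fixed multiset of values on $z_1,\dots,z_n$. By the rearrangement inequality, all the sums $\sum_j\alpha_e(z_j)\alpha_{e'}(z_j)$ are maximal exactly when any two coordinates are similarly ordered. This is (4).
\end{itemize}
A chain of vectors is determined by the multisets of values of its coordinates. The claim follows.

Let $\theta=\sum_i\eps^i\theta_i$, with $\eps>0$ so small that every standard pair has smaller weight than all other pairs with the same sum. Let $J$ be the ideal generated by the monomials $x_zx_{z'}$ of nonstandard pairs. These monomials are squarefree, and $J\subseteq\init_{-\theta}I_P$. By the claim, the quotients by $J$ and by $I_P$ both have dimension $|nP\cap M|$ in degree $n$. Hence $J=\init_{-\theta}I_P$. The claim also shows that the lattice points of $P$ affinely generate $M$. By \cite[Theorem~8.3 and Corollary~8.9]{Stu1}, the weight $\theta$ induces a unimodular triangulation of $P$ with Stanley--Reisner ideal $J$. It is flag because $J$ is quadratic.
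\end{proof}

We finish by writing a polytope as a sum of two coprime multiples, a device also used by Liu \cite{Liu}.

\begin{theorem}\label{thm:quadratic}
There is $\ell(\Sigma)\ge\ell_0(\Sigma)$ such that every lattice polytope $P$ with normal fan $\Sigma$ and edges of length at least $\ell(\Sigma)$ has a quadratic triangulation.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the group of integral piecewise linear functions on $\Sigma$, and write $h_Q$ for the support function of $Q$. The group $\Gamma/(d+1)\Gamma$ is finite. In each class fix the support function of a lattice polytope with normal fan $\Sigma$ and edges of length at least $\ell_0$. Such a representative is obtained by adding a large multiple of $(d+1)h_A$.

Given $P$, let $B_2$ be the representative of the class of $h_P$. Then
\[\frac{h_P-(d+2)h_{B_2}}{d+1}\in\Gamma.\]
There are finitely many choices of $B_2$. So if $\ell(\Sigma)$ is large enough, this is the support function of a lattice polytope $B_1$ with normal fan $\Sigma$ and edges of length at least $\ell_0$. Now $P=(d+1)B_1+(d+2)B_2$. Apply Theorem~\ref{thm:cayley} and Proposition~\ref{prop:sorting}.
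\end{proof}

\section{Exactness and further consequences}\label{sec:consequences}

\subsection{The upper bound}

For a toric ideal, the upper bound $I^w$ of \cite{BCMS} is the radical of $\init_wI$ by \cite{Zh}. It is therefore exact whenever $-w$ induces a unimodular triangulation.

\begin{cor}
For all $d$ and $\Delta$ there is a number $\ell$ with the following property. Let $P$ be a $d$-dimensional lattice polytope with edges of length at least $\ell$. Suppose that any $d$ of its primitive facet normals have determinant at most $\Delta$ in absolute value. Then $\Omega^*(I_P)$ contains a nonempty open cone on which $I_P^w=\init_wI_P$ is generated by squarefree quadratic monomials.
\end{cor}

\begin{proof}
Bring $d$ linearly independent facet normals into Hermite normal form, for which there are finitely many possibilities. By Cramer's rule the other normals then lie in a finite set. So there are finitely many normal fans up to $\mathrm{GL}(M)$, and Theorem~\ref{thm:quadratic} applies to each.
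\end{proof}

Since the number of Cayley summands is arbitrary, we also obtain triangulations of polytopes with short edges.

\begin{cor}
Let $B$ be a lattice polytope with a regular unimodular triangulation. For $y\in B$ let $P_y\subset V$ be a polytope with normal fan $\Sigma$, whose support function depends affinely on $y$. Suppose that $P_y$ is a lattice polytope with edges of length at least $\ell_0(\Sigma)$ whenever $y$ is a lattice point. Then $\{(y,x):y\in B,\ x\in P_y\}$ has a regular unimodular triangulation. It has a quadratic triangulation if $B$ has one and the lattice fibers satisfy the hypothesis of Theorem~\ref{thm:smooth}.
\end{cor}

\begin{proof}
Let $\psi$ induce the triangulation of $B$, and choose weights $w_y$ that make the family of all lattice fibers unimodular. The preimage of a unimodular simplex is lattice isomorphic to the Cayley sum of the fibers over its vertices. So $t\psi(y)+w_y(x)$ induces a unimodular triangulation for $t\gg0$. In the quadratic case, choose the family to be quadratic. A set of pairwise adjacent points then lies over one simplex of $B$, and spans a simplex there.
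\end{proof}

\subsection{The very affine setting}

Let $P_1,\dots,P_r$ be as in Theorem~\ref{thm:cayley}. Unimodularity is an open condition on the weights and is invariant under scaling, so we may take the weights $w_j$ to be integral. Over the field of Puiseux series in $t$, let $Z$ be the subscheme of the torus cut out by the Laurent polynomials
\[f_j=\sum_{x\in P_j\cap M}c_{j,x}\,t^{w_j(x)}\chi^x,\qquad c_{j,x}\in\bC^\times.\]

\begin{cor}
For every choice of the $c_{j,x}$ and every rational $p\in V^*$, the initial degeneration $\init_pZ$ is either empty or smooth and irreducible of dimension $d-r$.
\end{cor}

\begin{proof}
The form $\init_pf_j$ has support $P_j[w_j,p]$. If one of these supports is a point, then $\init_pZ$ is empty. Otherwise, by independence, there are torus coordinates in which the initial forms are, up to units, of the form $1+y_1+\dots+y_s$ in disjoint sets of variables. They form a regular sequence and define a smooth irreducible variety of dimension $d-r$. By the local criterion of flatness, the model of $Z$ cut out by the $f_j$, rescaled according to $p$, is flat along its special fiber. Hence this variety is $\init_pZ$.
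\end{proof}

\begin{remark}
When $\Sigma$ is singular, we have not shown that the triangulations in Theorem~\ref{thm:cayley} can be made flag for $r\ge2$. The collars in Lemma~\ref{lem:attach} move all facets at once, and the flagness argument of Lemma~\ref{lem:collar} does not apply to them.
\end{remark}

\end{document}
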